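\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\sym}{Sym}

\begin{document}
\title{Primitive coherent configurations with large automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX$ be a primitive coherent configuration of degree $n$. An upper bound for the indistinguishing number of $\cX$ is found in terms of its valencies. With the help of this bound, it is proved that for every $\varepsilon>0$ and all sufficiently large $n$, the configuration $\cX$ is a Cameron sandwich whenever it has at least $\exp(n^\varepsilon)$ automorphisms. This confirms a conjecture of Babai, with the list of exceptions corrected by Eberhard; the statement was known for $\varepsilon>1/3$. The classification of finite simple groups is not used. As a consequence, a non-schurian primitive coherent configuration has at most $\exp O(n^{1/8}\ln n)$ automorphisms, and this bound is sharp.
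\end{abstract}

\maketitle

\section{Introduction}

A homogeneous coherent configuration, or a scheme, is said to be primitive if each of its irreflexive basis relations is a connected graph (the definitions used below are collected in Section~\ref{s:cc}). The scheme associated with a transitive group is primitive exactly when the group is. However, many primitive schemes are not schurian, i.e., come from no group, and a basic problem of the theory is to find conditions that force schurity. For pseudocyclic and pseudo-TI schemes, asymptotic conditions of this kind were obtained in \cite{MP} and~\cite{CP}. Both papers start from an upper bound for the indistinguishing number that is special to the class under study. Here we bound this number for an arbitrary primitive scheme, and then determine the primitive schemes with many automorphisms.\medskip

The primitive groups of large order were described by Cameron~\cite{Ca}, who used the classification of finite simple groups (CFSG): they act on $d$-tuples of $h$-subsets of an $m$-set. Babai conjectured that, for every $\varepsilon>0$, a primitive scheme of large degree $n$ with at least $\exp(n^\varepsilon)$ automorphisms is associated with one of these groups (see \cite[Conjecture~1.2]{SW}). Eberhard~\cite{Eb} found non-schurian counterexamples for $\varepsilon=1/8$ and proposed to enlarge the list of exceptions as follows.

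\begin{definition}\label{d:sand}
Let $\Omega$ be the set of all $d$-tuples of $h$-subsets of an $m$-set. The type of a pair $(\alpha,\beta)\in\Omega^2$ is the vector $(|\alpha_1\cap\beta_1|,\ldots,|\alpha_d\cap\beta_d|)$. A scheme on $\Omega$, and any scheme isomorphic to it, is called a Cameron sandwich if pairs of the same type lie in the same basis relation, and the types of any two pairs of one basis relation coincide up to the order of coordinates.
\end{definition}

Our main result is that, with this correction, Babai's conjecture is true.

\begin{theorem}\label{t:main}
For every $\varepsilon>0$ there exists $n_\varepsilon$ such that each primitive scheme of degree $n\ge n_\varepsilon$ with at least $\exp(n^\varepsilon)$ automorphisms is a Cameron sandwich.
\end{theorem}

The statement was proved for $\varepsilon>1/2$ by Babai~\cite{B81} in 1981, and for $\varepsilon>1/3$ by Sun and Wilmes~\cite{SW}. For schemes of rank~$3$, Chen, Sun, and Teng reached $\varepsilon>9/37$ (see~\cite{SW}). The related problem of bounding the minimal degree of the automorphism group was studied for rank~$4$ in~\cite{Ki} and for distance-regular graphs in~\cite{PS}. Theorem~\ref{t:main} assumes nothing about the rank or about the transitivity of the automorphism group, and its proof does not depend on CFSG.\medskip

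According to \cite[Theorem~1.6 and the proof of Proposition~1.8]{Eb}, a non-schurian primitive Cameron sandwich has at most $\exp O(n^{1/8}\ln n)$ automorphisms, and for each $m\ge3$ there is one of degree $m^8$ with $8(m!)^8$ automorphisms. We therefore obtain the following criterion for schurity.

\begin{corollary}\label{c:schur}
There is a constant $C$ such that every primitive scheme of degree $n$ with more than $\exp(Cn^{1/8}\ln n)$ automorphisms is schurian. Up to the value of $C$, this bound is best possible.
\end{corollary}

The proof of Theorem~\ref{t:main} begins with an inequality valid for all primitive schemes.

\begin{theorem}\label{t:ind}
Let $\cX=(\Omega,S)$ be a primitive scheme of degree $n>1$ with maximum valency $k$. Then its indistinguishing number satisfies
$$
c(\cX)\le\sum_{s\in S}n_s\log_n n_s\le n\log_nk.
$$
\end{theorem}

\begin{corollary}\label{c:base}
In the notation of Theorem~\ref{t:ind},
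$\ \ln|\aut(\cX)|\le \dfrac{3n}{n-k}\,\ln^3n$.
\end{corollary}

A stronger form of the conjecture replaces $n^\varepsilon$ by a power of $\ln n$, see \cite[Conjecture~1.7]{Eb}. Corollary~\ref{c:base} confirms that form for the schemes with $n-k\ge n/(\ln n)^{O(1)}$. We do not prove it for the remaining schemes.\medskip

Section~\ref{s:ind} contains the proofs of Theorem~\ref{t:ind} and Corollary~\ref{c:base}. They reduce Theorem~\ref{t:main} to schemes in which one basis relation covers almost all pairs; the graph formed by the other pairs is studied in Section~\ref{s:dom}. The central step is made in Section~\ref{s:ab}, where a large abelian automorphism group is shown to force large cliques in this graph. In Section~\ref{s:stars} these cliques are used as coordinates, and Section~\ref{s:proof} completes the proof.\medskip

{\bf Notation.}
The symbol $\Omega$ stands for a finite set of cardinality $n$.

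For $s\subseteq\Omega^2$ and $\alpha\in\Omega$, we write $s^*$ for the transpose of $s$, and $\alpha s$ for the set of all $\beta$ with $(\alpha,\beta)\in s$.

The characteristic function of $Y\subseteq\Omega$ is denoted by $\mathbf 1_Y$. Functions on $\Omega$ carry the standard inner product and norm.

For $K\le\sym(\Omega)$, the pointwise stabilizer of points or tuples $\alpha,I,\ldots$ is denoted by $K_{\alpha,I,\ldots}$.

We abbreviate $X\cup\{a\}$ and $X\setminus\{a\}$ to $X+a$ and $X-a$.

\section{Coherent configurations}\label{s:cc}

The facts recalled in this section are standard, see~\cite{CPb}.

\subsection{Schemes.}
A {\it scheme} is a pair $\cX=(\Omega,S)$ in which $S$ is a partition of $\Omega^2$ with three properties: the diagonal belongs to $S$; $s^*\in S$ for all $s\in S$; and for $r,s,t\in S$ the number $|\alpha r\cap\beta s^*|$ is the same for all $(\alpha,\beta)\in t$. We refer to the last property as {\it coherence}. The elements of $S$ are the {\it basis relations}; the one containing $(\alpha,\beta)$ is denoted by $r(\alpha,\beta)$. The unions of basis relations form the set $S^\cup$. For $s\in S^\cup$, the {\it valency} $n_s=|\alpha s|=|\alpha s^*|$ is independent of $\alpha$. The group $\aut(\cX)$ consists of the permutations of $\Omega$ that preserve every basis relation, and $\cX$ is {\it schurian} if $S$ is the set of orbits of a permutation group on $\Omega^2$.

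The adjacency matrices $A_s$, $s\in S$, span the {\it adjacency algebra} of $\cX$. In particular, the distance between $\alpha$ and $\beta$ in a graph belonging to $S^\cup$ depends only on $r(\alpha,\beta)$.

\subsection{Primitivity and the indistinguishing number.}
In a primitive scheme, every irreflexive basis relation is strongly connected, and $S^\cup$ contains no equivalence relation other than the diagonal and $\Omega^2$.

A point $\gamma$ {\it distinguishes} $\alpha$ and $\beta$ if $r(\gamma,\alpha)\ne r(\gamma,\beta)$. The number of points that do not distinguish them depends only on $s=r(\alpha,\beta)$ and is denoted by $c(s)$. The {\it indistinguishing number} $c(\cX)$ is the maximum of $c(s)$ over the irreflexive $s\in S$.

\subsection{Equitable partitions.}
A partition $\pi$ of $\Omega$ is {\it equitable} if, for all $s\in S$ and $C\in\pi$, the number $|\alpha s\cap C|$ depends only on the class of $\alpha$. Examples are the orbit partition of a subgroup of $\aut(\cX)$, and the partition $\pi_\gamma=\{\gamma s:\ s\in S\}$. The {\it entropy} of $\pi$ is
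$$
H(\pi)=\sum_{C\in\pi}\frac{|C|}n\ln\frac n{|C|}\ \ge\ 1-\max_{C\in\pi}\frac{|C|}{n}.
$$

\section{The indistinguishing number of a primitive scheme}\label{s:ind}

\subsection{An entropy inequality.}
The proof of the next theorem rests on the classical formula for the growth of entropy along the heat flow.

\begin{theorem}\label{t:ent}
Let $\pi$ be an equitable partition of a primitive scheme, $s$ an irreflexive basis relation, and $\theta$ the proportion of pairs of $s$ that join different classes of $\pi$. Then $H(\pi)\le\theta\ln n$.
\end{theorem}
\begin{proof}
Put $D=(A_s+A_{s^*})/(2n_s)-I$ and $p_\tau=e^{\tau D}$. For $\tau>0$, the matrix $p_\tau$ is positive and stochastic, and lies in the adjacency algebra. Its entries tend to $1/n$ as $\tau\to\infty$. Set
$$
H_\pi(\tau)=-\frac1n\sum_{\alpha\in\Omega}\sum_{C\in\pi}p_\tau(\alpha,C)\ln p_\tau(\alpha,C),\qquad p_\tau(\alpha,C)=\sum_{\gamma\in C}p_\tau(\alpha,\gamma).
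$$
Then $H_\pi(0)=0$ and $H_\pi(\infty)=H(\pi)$. For any functions $f$ and $g$,
$$
-\langle Df,g\rangle=\frac1{2n_s}\sum_{(\alpha,\beta)\in s}(f(\alpha)-f(\beta))(g(\alpha)-g(\beta)).
$$
Hence, with $\psi(x,y)=(x-y)\ln(x/y)$, we have
$$
H'_\pi(\tau)=\frac1{2|s|}\sum_{(\alpha,\beta)\in s}J_\pi(\alpha,\beta),\qquad J_\pi(\alpha,\beta)=\sum_{C\in\pi}\psi\bigl(p_\tau(\alpha,C),p_\tau(\beta,C)\bigr).
$$
The same formulas hold for the partition $\pi_0$ into singletons.

The function $\psi$ is convex and homogeneous, and hence subadditive. Therefore $J_\pi\le J_{\pi_0}$. Since $\pi$ is equitable, $J_\pi(\alpha,\beta)=0$ when $\alpha$ and $\beta$ lie in one class. Finally, $J_{\pi_0}$ is constant on $s$ by coherence. Thus $H'_\pi\le\theta H'_{\pi_0}$, and integration gives $H(\pi)\le\theta H(\pi_0)=\theta\ln n$.
\end{proof}

\subsection{Proofs of Theorem~\ref{t:ind} and Corollary~\ref{c:base}.}
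Apply Theorem~\ref{t:ent} to $\pi_\gamma$ and average over $\gamma$. This gives
$$
1-\frac{c(s)}n\ge\frac{H(\pi_\gamma)}{\ln n}=1-\frac1n\sum_{r\in S}n_r\log_nn_r,
$$
which is Theorem~\ref{t:ind}. To obtain the corollary, we argue as in~\cite{B81}; we may assume that $n\ge3$. Put $q=n/(n-k)$. Since $H(\pi_\gamma)\ge1/q$, a random point distinguishes two given points with probability at least $1/(q\ln n)$. So there are $\lceil2q\ln^2n\rceil$ points that together distinguish all pairs. An automorphism is determined by the images of these points.\qed

\subsection{Abelian subgroups.}
Proposition~\ref{p:ab} below follows from a theorem of Pyber~\cite{Py}. We deduce it from Theorem~\ref{t:ent} in order to avoid CFSG.

\begin{lemma}\label{l:prim}
Let $n\ge3$, $j\ge2$, and let $G$ be a primitive group of degree at most~$n$ that has no section $\sym(j)$. Then $\ln|G|\le5j^2\ln^3n$.
\end{lemma}
\begin{proof}
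Call an orbit large if it contains more than a fraction $1-1/(2j)$ of the points. Suppose that the pointwise stabilizer of every set of fewer than $j$ points has a large orbit. Consider the $j$-tuples in which each entry lies in the large orbit of the stabilizer of the preceding entries. They have distinct entries and form one $G$-orbit containing more than half of all $j$-tuples. This orbit is therefore invariant under permutations of coordinates, and $G$ has a section $\sym(j)$, a contradiction.

Thus there is a set $B$ with $|B|<j$ whose pointwise stabilizer has orbit partition $\pi$ with $H(\pi)\ge1/(2j)$. Apply Theorem~\ref{t:ent} to the scheme of $G$. It shows that for a random $g\in G$, the partition $\pi^g$ separates two given points with probability at least $1/(2j\ln n)$. Hence some $\lceil4j\ln^2n\rceil$ of these partitions separate all pairs. The union of the corresponding sets $B^g$ has trivial pointwise stabilizer.
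\end{proof}

\begin{proposition}\label{p:ab}
Let $\varepsilon>0$ and let $n$ be sufficiently large. Every group $G\le\sym(n)$ of order at least $\exp(n^\varepsilon)$ has an abelian subgroup of order at least $\exp(n^{\varepsilon/20})$.
\end{proposition}
\begin{proof}
First we find a solvable subgroup $G_0$ with $\log_2|G_0|\ge n^{\varepsilon/4}$. Let $j=\lceil n^{\varepsilon/3}\rceil$. If $G$ has a section $\sym(j)$, take a Sylow $2$-subgroup. Suppose it has none. Each composition factor of $G$ is a composition factor of a primitive group of degree at most $n$ that is a section of $G$. By Lemma~\ref{l:prim}, the composition length of $G$ is at least $n^{\varepsilon/4}$.

Now every finite group $G$ has a solvable subgroup of no smaller composition length. Indeed, let $R\ne G$ be the solvable radical, $N/R$ a minimal normal subgroup of $G/R$, and $P/R\ne1$ a Sylow subgroup of $N/R$. Then $N_G(P)$ is a proper subgroup with $N_G(P)N=G$, and the composition length of $P$ is at least that of $N$. So induction applies to $N_G(P)$.

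Let $F$ be the Fitting subgroup of $G_0$, and let $A$ be a maximal abelian normal subgroup of $F$. Then $C_{G_0}(F)\le F$ and $C_F(A)=A$. Therefore $|G_0|\le|F|^{1+\log_2|F|}$ and $|F|\le|A|^{1+\log_2|A|}$, and $A$ is as required.
\end{proof}

\section{Schemes with a dominant relation}\label{s:dom}

\subsection{Conventions.}
For the rest of the paper, fix $\varepsilon>0$ and a sequence of primitive schemes $\cX=(\Omega,S)$ with $n\to\infty$ and $|\aut(\cX)|\ge\exp(n^\varepsilon)$. To prove Theorem~\ref{t:main}, it suffices to show that every such sequence contains a Cameron sandwich. So we may freely pass to subsequences.

We write $x\lesssim y$ for $x=O(y)$, and $x\asymp y$ for $x\lesssim y\lesssim x$. All estimates are uniform in the points and relations involved. A quantity is {\it negligible} if it is $O(n^{-\zeta})$ for some constant $\zeta>0$. We say that {\it almost every} object with a property $\mathsf P$ has a property $\mathsf Q$ if the probability that a random object has $\mathsf P$ but not $\mathsf Q$ is negligible. Distributions are uniform unless specified. Such statements remain true for any distribution of {\it bounded density} with respect to the uniform one.

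\subsection{Adjacency.}
Let $t$ be a basis relation of maximum valency $k$, and put $\rho=n-k$ and $q=n/\rho$. By Corollary~\ref{c:base},
\begin{equation}\label{e:q}
q\ge n^{\varepsilon/2}.
\end{equation}
In particular, $t=t^*$. As in~\cite{SW}, we study the complement of $t$. Call $\alpha$ and $\beta$ {\it adjacent}, and write $\alpha\sim\beta$, if $(\alpha,\beta)\notin t$. Each point is adjacent to itself. The set $N(\alpha)$ of all neighbors of $\alpha$ has cardinality $\rho$. A {\it clique} is a set of pairwise adjacent points.

\begin{lemma}\label{l:gen}
Let $s\in S^\cup$ and $\alpha\in\Omega$. Let $Y$ be either a set $N(\gamma)$ or a maximal clique, and suppose that $\alpha\notin Y$. Then $|\alpha s\cap Y|\le2n_s/q$.
\end{lemma}
\begin{proof}
The number $|\alpha s\cap N(\gamma)|$ is the same for all $k\ge n/2$ points $\gamma\not\sim\alpha$, and its sum over all $\gamma\in\Omega$ is $n_s\rho$. A maximal clique that avoids $\alpha$ lies in $N(\gamma)$ for some $\gamma\not\sim\alpha$.
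\end{proof}

Put $\mu=2\rho/q=o(\rho)$. The following consequences will be used without reference. Two non-adjacent points have at most $\mu$ common neighbors. A point outside a maximal clique has at most $\mu$ neighbors in it, and so two maximal cliques share at most $\mu$ points. Finally, $n_s\ge q/2$ for every irreflexive $s\in S$, because some pair of $s$ enters $N(\gamma)$.

\subsection{Expansion.}
The passage from diameter to spectral gap in the next proof is a familiar one, cf.~\cite{PS}.

\begin{lemma}\label{l:gap}
Let $s\in S$ be irreflexive and $v=s\cup s^*$. If $1-\lambda$ is the second largest eigenvalue of $A_v/n_v$, then $\lambda\gtrsim1$. Consequently,
\begin{enumerate}
\item[(1)] every set $Y$ with $|Y|\le n/2$ is left by $\gtrsim n_v|Y|$ pairs of $v$;
\item[(2)] $|N(\beta)\setminus N(\alpha)|\gtrsim\rho$ for all distinct points $\alpha$ and $\beta$.
\end{enumerate}
\end{lemma}
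\begin{proof}
All pairs of $t$ are at the same distance $R$ in the graph $v$. Let $2^{j-1}\le R<2^j$. Fix a point $\beta_0$ and choose points $\gamma_1,\ldots,\gamma_j$ at random. As long as $\gamma_i\not\sim\beta_{i-1}$, obtain $\beta_i$ from $\beta_{i-1}$ by making $2^{j-i}$ steps along a shortest path to $\gamma_i$. With probability $(k/n)^j$, the point $\beta_j$ is defined. In this case its distance from $\gamma_i$ is at most $(R-2^{j-i})+(2^{j-i}-1)<R$, and so $\beta_j$ is adjacent to every $\gamma_i$.

On the other hand, the $\gamma_i$ have a common neighbor with probability at most $n(\rho/n)^j$. Thus $(q-1)^j\le n$, and $R=O(1)$ by~\eqref{e:q}. Any two points have a common non-neighbor, so the diameter of $v$ is at most $2R$.

The projection onto the $(1-\lambda)$-eigenspace lies in the adjacency algebra. Hence its rows, after a common scaling, are unit vectors $x_\alpha$ with $\|x_\alpha-x_\beta\|^2=2\lambda$ for all $(\alpha,\beta)\in v$. Their sum is zero, so two of them are at distance at least $\sqrt2$. Therefore $\lambda\ge1/(4R^2)$.

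Statement (1) is the usual consequence of a spectral gap. Summing it over the sets $Y=N(\gamma)$, $\gamma\in\Omega$, we get (2) for $(\alpha,\beta)\in v$.
\end{proof}

\section{Abelian automorphism groups}\label{s:ab}

\subsection{Main statement.}
A set of points is called a {\it near-clique} if it contains only $o(\rho^2)$ non-adjacent pairs.

\begin{theorem}\label{t:near}
After passing to a subsequence, one can find distinct points $\alpha$ and $\beta$ such that $N(\beta)\setminus N(\alpha)$ is a near-clique.
\end{theorem}

The proof is given in Subsection~\ref{ss:near}. Its plan is as follows. In a suitable abelian group $K\le\aut(\cX)$, random points can be moved independently of one another. Nevertheless, if $\beta$ is a closest point to $\alpha$, then fixing $\alpha$ and one typical point of $N(\beta)\setminus N(\alpha)$ often fixes $\beta$. This produces many coincidences between stabilizers, and they can be reconciled with independence only in the presence of a near-clique.

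\subsection{Independent tuples.}
A tuple of points is {\it independent} for a group $K$ if $K$ is transitive on the product of their orbits. The next lemma is an instance of the well-known pinning argument, see, e.g.,~\cite{RT}.

\begin{lemma}\label{l:pin}
Let $j=\lceil n^{\varepsilon/100}\rceil$. There is an abelian group $1\ne K\le\aut(\cX)$ for which almost every $j$-tuple is independent.
\end{lemma}
\begin{proof}
Let $A\le\aut(\cX)$ be given by Proposition~\ref{p:ab}. Let $d_i$ be the mean of $\ln|\gamma^{A_I}|$ over the points $\gamma$ and $i$-tuples $I$. Since $\ln n\ge d_0\ge d_1\ge\cdots\ge0$, there is $i\le j^4$ with $d_i-d_{i+j}\le j^{-3}\ln n$. For a random $i$-tuple $I$ and a random $j$-tuple, the logarithm of the number of $A_I$-orbits on the product of the $j$ orbits has mean
$$
jd_i-(d_i+\cdots+d_{i+j-1})\le j^{-2}\ln n.
$$
So $K=A_I$ has the required property for some $I$. Moreover, $|A:K|\le n^{j^4}<|A|$.
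\end{proof}

We fix $K$ and $j$ until the end of the section. Put $Q(\beta,\gamma)=|K:K_\beta K_\gamma|$. Thus $\beta$ and $\gamma$ are independent if and only if $Q(\beta,\gamma)=1$.

\subsection{Sharp flags.}
Let $\delta$ be the minimum of $|N(\beta)\setminus N(\alpha)|$ over $\alpha\ne\beta$; by Lemma~\ref{l:gap}, $\delta\asymp\rho$. Choose $s\in S$ on which the minimum is attained, and put $v=s\cup s^*$. The pairs of $v$ are called {\it edges}. For an edge $e=(\alpha,\beta)$, set
$$
e^*=(\beta,\alpha),\qquad X_e=N(\beta)\setminus N(\alpha),\qquad T_e=\beta^{K_\alpha},\qquad \nu_e(\gamma)=|N(\gamma)\cap T_e|.
$$
A {\it flag} is a pair $(e,\gamma)$ with $\gamma\in X_e$. It is {\it sharp} if $\nu_e(\gamma)=1$; in this case
\begin{equation}\label{e:sharp}
K_{\alpha,\gamma}\le K_\beta.
\end{equation}

Let $X_e^\circ$ consist of the points of $X_e$ that are independent of $\alpha$. For a random flag, the pair $(\alpha,\gamma)$ is uniformly distributed on $t$ by coherence. Hence there is a constant $\zeta>0$ such that $\eta=n^{-\zeta}\ge1/q$ and almost every edge is {\it regular} in the following sense: $|X_e^\circ|$ and $|X_{e^*}^\circ|$ are at least $(1-\eta)\delta$, and $\beta$ is independent of all but $\eta n$ points.

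For a nonempty set $T$ of points, let $p_T$ be the average of the functions $\mathbf 1_{N(\beta)}$, $\beta\in T$. The minimality of $\delta$ gives
\begin{equation}\label{e:norm}
\|p_T\|^2\le\rho-\delta+\delta/|T|.
\end{equation}
If $T'\times T\subseteq v$, then $\langle p_{T'},p_T\rangle=\rho-\delta$, and therefore
\begin{equation}\label{e:bic}
\|p_T-p_{T'}\|^2\le\delta/|T|+\delta/|T'|.
\end{equation}
For $H\le K$, let $\Pi_H$ be the orthogonal projection onto the $H$-invariant functions. Then $p_{\beta^H}=\Pi_H\mathbf 1_{N(\beta)}$. In particular, for any $K_\alpha$-invariant function $f$,
\begin{equation}\label{e:inv}
\langle f,p_{T_e}\rangle=\sum_{\gamma\in N(\beta)}f(\gamma).
\end{equation}

\begin{lemma}\label{l:basic}
Let $e=(\alpha,\beta)$ be a regular edge. Then
\begin{equation}\label{e:star}
\sum_{\gamma\in X_e^\circ}\frac{\nu_e(\gamma)-1}{|T_e|}\le\frac{\eta\delta}{|T_e|}+\frac{\eta\delta}{|T_{e^*}|},
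\end{equation}
\begin{equation}\label{e:Q}
Q(\beta,\gamma)\le|T_e|\le\nu_e(\gamma)\,Q(\beta,\gamma)\qquad\text{for all }\gamma\in X_e^\circ.
\end{equation}
\end{lemma}
\begin{proof}
As $K$ is abelian, $T_{e^*}\times T_e$ is the orbit of $e$ under $K_\alpha K_\beta$ and lies in $v$. The set $Z$ of the points that are independent of $\alpha$ and not adjacent to it is $K$-invariant, and $p_{T_{e^*}}$ vanishes on $Z$. By~\eqref{e:inv}, the sum of $p_{T_e}^2$ over $Z$ equals $\sum_{\gamma\in X_e^\circ}\nu_e(\gamma)/|T_e|$. The same holds with $e$ and $e^*$ interchanged. So \eqref{e:bic} yields
$$
\sum_{\gamma\in X_e^\circ}\frac{\nu_e(\gamma)}{|T_e|}+\frac{|X^\circ_{e^*}|}{|T_{e^*}|}\le\frac\delta{|T_e|}+\frac\delta{|T_{e^*}|},
$$
which implies~\eqref{e:star}.

If $\gamma\in X_e^\circ$, then $K_\alpha K_\gamma=K$. So $H=K_\alpha\cap K_\beta K_\gamma$ has index $Q(\beta,\gamma)$ in $K_\alpha$, and it contains $K_{\alpha,\beta}$. Thus $|\beta^H|=|T_e|/Q(\beta,\gamma)$. Since $\beta^H\subseteq T_e\cap\beta^{K_\gamma}\subseteq T_e\cap N(\gamma)$, we obtain~\eqref{e:Q}.
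\end{proof}

Inequality~\eqref{e:star} says little if $T_e$ is much larger than $T_{e^*}$. In the extreme case, the orbit $T_{e^*}$ can be replaced by a larger set.

\begin{lemma}\label{l:mixed}
Almost every flag $(e,\gamma)$ with $|T_{e^*}|=1$ is sharp.
\end{lemma}
\begin{proof}
Let $e=(\alpha,\beta)$ be regular with $|T_{e^*}|=1$, i.e., $K_\beta\le K_\alpha$. If $|T_e|\le\eta^{-1/2}$, then by~\eqref{e:star} at most $3\sqrt\eta\,\delta$ flags on $e$ are not sharp. Otherwise we call $e$ {\it wide}. We first prove the following claim.
\medskip

{\it For a fixed point $\beta$, the number of different groups $K_\alpha$ with $(\alpha,\beta)$ wide is $O(1)$.}
\medskip

Put $x=\mathbf 1_{N(\beta)}$, and let $x=\sum x_\chi$ be its decomposition according to the characters of $K$. Define a measure on the characters by $\sigma(\chi)=\|x_\chi\|^2$; its total mass is $\rho$. Let $F_H$ be the set of characters that are nontrivial on $H\le K$. By~\eqref{e:norm},
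\begin{equation}\label{e:F}
\sigma(F_H)=\|(1-\Pi_H)x\|^2\ge\delta\,(1-1/|\beta^H|).
\end{equation}
Let $e=(\alpha,\beta)$ be wide and $C=N(\alpha)\cap N(\beta)$. The function $p_{T_e}=\Pi_{K_\alpha}x$ has sum $\rho-\delta$ over $N(\alpha)$ and vanishes on $X_{e^*}^\circ$. So its sum over $C$ is at least $\rho-\delta-\eta\delta$, and \eqref{e:norm} gives
\begin{equation}\label{e:core}
\|\Pi_{K_\alpha}x-\mathbf 1_C\|^2\le\delta/|T_e|+2\eta\delta\le3\sqrt\eta\,\delta.
\end{equation}
In particular, $\sigma(F_{K_\alpha})=(1+o(1))\delta$.

The set $X^\circ_{e^*}$ is $K$-invariant, because $\gamma^K=\gamma^{K_\beta}$ for each of its points and $K_\beta$ fixes $e$. By~\eqref{e:core}, $\mathbf 1_{N(\alpha)}$ differs from $\Pi_{K_\alpha}x+\mathbf 1_{X^\circ_{e^*}}$ by a vector of norm $o(\sqrt\delta)$. If $H\not\le K_\alpha$, then $\|(1-\Pi_H)\mathbf 1_{N(\alpha)}\|^2\ge\delta/2$ by~\eqref{e:norm}, and consequently
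\begin{equation}\label{e:sep}
\sigma(F_H\setminus F_{K_\alpha})=\|(1-\Pi_H)\Pi_{K_\alpha}x\|^2\ge\delta/3.
\end{equation}

Fix a constant integer $l\ge2$ with $\eta^{-l/2}\ge n^2$. Suppose that there are $M$ different groups $K_\alpha$ as in the claim, where $M$ is a large constant. Consider the atoms of the Boolean algebra generated by the $M$ sets $F_{K_\alpha}$, and discard those of measure less than $\kappa\delta$, where $\kappa=2^{-M}/6$. By~\eqref{e:sep}, any two of the sets still differ in measure at least $\delta/6\gtrsim\rho$. So a random choice gives $O(\ln M)$ remaining atoms on which the $M$ sets have distinct traces. If $M$ is large enough, then by the Sauer--Shelah lemma some $l$ of these atoms are shattered. Hence there are $H_1,\ldots,H_l$ among our groups such that
$$
\sigma\Bigl(F_{H_i}\setminus\bigcup_{i'\ne i}F_{H_{i'}}\Bigr)\ge\kappa\delta,\qquad i=1,\ldots,l.
$$
Put $H_i'=H_i\cap\prod_{i'\ne i}H_{i'}$; this group contains $K_\beta$. The characters in the last display are trivial on $H_i'$, so $\sigma(F_{H'_i})\le(1-\kappa+o(1))\delta$. By~\eqref{e:F}, $|H_i':K_\beta|\le2/\kappa$. It follows that
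$$
n\ge|H_1\cdots H_l:K_\beta|\ge\prod_i|H_i:H_i'|\ge(\kappa/2)^l\eta^{-l/2}\gtrsim n^2.
$$
This contradiction proves the claim.\medskip

For a wide edge $e=(\alpha,\beta)$, let $T'$ consist of all $\alpha'$ such that $(\alpha',\beta)$ is wide and $K_{\alpha'}=K_\alpha$. Then $T'\times T_e\subseteq v$. By the claim, $|T'|\ge\eta^{1/4}n_v$ for almost every wide edge; let $e$ be such an edge. Put $p=p_{T_e}$, $y=\eta^{-1/2}/q<1$, and $Z=\{\gamma:\ y<p(\gamma)<1\}$.

If $0<p(\gamma)<1$, then $\gamma$ is not independent of $\beta$. So by~\eqref{e:inv}, at most $y\eta n=\sqrt\eta\,\rho$ points of $N(\beta)$ satisfy $p\le y$. By~\eqref{e:core}, at most $3\sqrt\eta\,\delta$ points of $X_e$ satisfy $p=1$. Thus $|X_e\setminus Z|\lesssim\sqrt\eta\,\delta$.

Each $\gamma\in Z$ has a non-neighbor $\beta'\in T_e$, and $T'\subseteq\beta'v$. By Lemma~\ref{l:gen}, we get $p_{T'}(\gamma)\le2\eta^{1/4}y$. Since $n_v\ge q/2$, also $1/|T'|\le2\eta^{1/4}y$. Let $\Sigma$ be the sum of $p$ over $X_e\cap Z$. By~\eqref{e:inv} and~\eqref{e:bic},
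$$
(1-2\eta^{1/4})^2\,\Sigma\le\|p-p_{T'}\|^2\le\delta/|T_e|+2\eta^{1/4}y\delta.
$$
As $\Sigma\ge y\delta/2$, this implies that $\sum_{\gamma\in X_e\cap Z}\nu_e(\gamma)=|T_e|\,\Sigma\le\delta/(1-8\eta^{1/4})$. Therefore only $O(\eta^{1/4}\delta)$ flags on $e$ are not sharp.
\end{proof}

\begin{lemma}\label{l:type}
After passing to a subsequence, one of the following statements holds:
\begin{enumerate}
\item[(1)] $|T_e|=1$ for almost every edge $e$;
\item[(2)] there is a number $Q$ such that the set $\cE$ of edges with $1<|T_e|\le Q$ contains a fraction $n^{-o(1)}$ of all edges, and almost every flag $((\alpha,\beta),\gamma)$ with $Q(\beta,\gamma)\le Q$ is sharp.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Q_i=\eta^{-i/2}$ for $0\le i\le\lceil2/\zeta\rceil$. We may assume that, for each $i$, the fraction of edges with $1<|T_e|\le Q_i$ is either negligible or $n^{-o(1)}$. If (1) fails, take the least $i$ of the second kind; then $i\ge1$. Put $Q=Q_i$.

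If $|T_e|=1$, then all flags on $e$ are sharp, and the case $|T_{e^*}|=1$ is covered by Lemma~\ref{l:mixed}. Almost every other edge is regular and has $|T_e|,|T_{e^*}|>Q_{i-1}$. For such an edge, the right-hand side of~\eqref{e:star} is at most $2\eta\delta/Q_{i-1}$. By~\eqref{e:Q}, each $\gamma\in X_e^\circ$ with $\nu_e(\gamma)\ge2$ and $Q(\beta,\gamma)\le Q$ contributes at least $1/(2Q)$ to the left-hand side. So there are at most $4\sqrt\eta\,\delta$ such points.
\end{proof}

\subsection{Linked edges.}
Edges $e=(\alpha,\beta)$ and $e'=(\alpha',\beta')$ are {\it linked} if $\beta'\in X_e$ and $\beta\in X_{e'}$. The edges linked with $e$ correspond to the pairs $(\beta',\alpha')\in v$ that lead from $X_e$ to the outside of $N(\beta)$. Every other pair leaving $X_e$ ends in $N(\alpha)$. By Lemmas~\ref{l:gen} and~\ref{l:gap}, each edge is therefore linked with $\asymp\delta n_v$ edges.

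A random {\it path} consists of a random edge $e_0$ and two edges $e_1,e_2$ chosen independently among those linked with $e_0$. Write $e_i=(\alpha_i,\beta_i)$. Each path has probability $\asymp1/(n\delta^2n_v^3)$. Hence the following objects have bounded density:
\begin{enumerate}
\item[(D1)] the flags $(e_0,\beta_i)$ and $(e_i,\beta_0)$, $i=1,2$;
\item[(D2)] the triples $(e_1,\alpha_2,\alpha_0)$ and $(e_2,\alpha_1,\alpha_0)$ in $v\times\Omega^2$;
\item[(D3)] the pair $(e_1,e_2)\in v\times v$, on the event $\beta_1\not\sim\beta_2$.
\end{enumerate}
Indeed, (D1) holds because a flag determines the linked pair up to $n_v$ choices. In (D2), each of the two missing points can be chosen in at most $2n_v/q$ ways by Lemma~\ref{l:gen}. In (D3), there are at most $\mu n_v$ choices for $e_0$. It remains to use $\delta q\asymp n$.

The second step of the next proof is the doubling argument familiar from lower bounds for two-query locally decodable codes, cf.~\cite{GKST}.

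\begin{lemma}\label{l:link}
In case {\rm(2)} of Lemma~\ref{l:type}, almost every path with $e_0\in\cE$ has $\beta_1\sim\beta_2$.
\end{lemma}
\begin{proof}
{\it Step 1.} By (D1) and~\eqref{e:Q}, almost every path with $e_0\in\cE$ satisfies $Q(\beta_0,\beta_i)\le Q$ for $i=1,2$. Hence, for almost every such path, the four flags in (D1) are sharp and $|T_{e_i}|=Q(\beta_0,\beta_i)=|T_{e_0}|$. So $e_1,e_2\in\cE$. Moreover, by~\eqref{e:sharp}, the points $\beta_0,\beta_1,\beta_2$ have the same stabilizer in $K_{\alpha_0,\alpha_1,\alpha_2}$.\smallskip

{\it Step 2.} For a tuple $I$, an edge $e=(\alpha,\beta)$ and a point $\alpha'$, let $z(I,e,\alpha')$ be the number of points that have the same stabilizer as $\beta$ in $K_{I,\alpha,\alpha'}$. This number does not decrease when a point is added to $I$. The mean of $\ln z$ lies between $0$ and $\ln n$. So there is $i\le j-4$ such that this mean grows by at most $\ln n/(j-3)$ when the length of $I$ passes from $i$ to $i+1$. From now on, $I$ is a random $i$-tuple, chosen independently of the path. By Markov's inequality and (D2), the probability that adding $\alpha_0$ to $I$ at least doubles $z(I,e_1,\alpha_2)$ or $z(I,e_2,\alpha_1)$ is negligible.

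Take a path as in Step~1. If $\beta_1$ and $\beta_2$ have different stabilizers in $K_{I,\alpha_1,\alpha_2}$, then adding $\alpha_0$ merges their classes, and the smaller class at least doubles. Consequently, for almost every $I$ and path with $e_0\in\cE$,
\begin{equation}\label{e:eq}
e_1,e_2\in\cE\quad\text{and}\quad K_{I,\alpha_1,\alpha_2,\beta_1}=K_{I,\alpha_1,\alpha_2,\beta_2}.
\end{equation}

{\it Step 3.} By (D3), it suffices to show that \eqref{e:eq} has negligible probability when $e_1$ and $e_2$ are chosen uniformly and independently in $v$. Choose $\gamma_1\in X_{e_1}$ and $\gamma_2\in X_{e_2}$ at random. The tuple $(I,\alpha_1,\gamma_1,\alpha_2,\gamma_2)$ has bounded density and length at most $j$. So, apart from an event of negligible probability, this tuple is independent and, if $e_1,e_2\in\cE$, the flags $(e_1,\gamma_1)$ and $(e_2,\gamma_2)$ are sharp.

In this situation, take $g\in K_{\alpha_2}$ that moves $\beta_2$. By independence, some element $g'\in K_{I,\alpha_1,\gamma_1,\alpha_2}$ agrees with $g$ on $\gamma_2$. By~\eqref{e:sharp}, $g'$ fixes $\beta_1$ and agrees with $g$ on $\beta_2$. Thus \eqref{e:eq} fails.
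\end{proof}

\subsection{Proof of Theorem~\ref{t:near}.}\label{ss:near}
Suppose that case (2) of Lemma~\ref{l:type} holds. For an edge $e=(\alpha,\beta)$, let $\xi$ be the distribution of $\beta'$, where $(\alpha',\beta')$ is a random edge linked with $e$. Then $\xi(\gamma)\lesssim1/\delta$ for all $\gamma$. As $\cE$ contains a fraction $n^{-o(1)}$ of the edges, Lemma~\ref{l:link} provides $e$ for which two independent $\xi$-random points are adjacent with probability $1-o(1)$.

The set $B=\{\gamma:\ \xi(N(\gamma))\ge2/3\}$ then has $\xi(B)=1-o(1)$. Any two of its points have $\gtrsim\delta$ common neighbors, and hence are adjacent. Let $a\supseteq B$ be a maximal clique and $Y=X_e\setminus a$. A pair of $v$ leaving $Y$ ends in $a$, in $N(\alpha)$, or outside $N(\beta)$. By Lemma~\ref{l:gen}, there are at most $4\delta n_v/q$ pairs of the first two kinds. There are $O(\xi(Y)\delta n_v)=o(\delta n_v)$ pairs of the third kind. By Lemma~\ref{l:gap}, $|Y|=o(\delta)$, and so $X_e$ is a near-clique.

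Now suppose that case (1) holds. Then $K_\alpha=K_\beta$ for almost every edge. By Lemma~\ref{l:gap}(1), applied to the classes of points with equal stabilizers, $n-o(n)$ points have one and the same stabilizer. Two of these points are independent, so this stabilizer is $K$. Thus the set $U$ of points moved by an element $1\ne g\in K$ has cardinality $o(n)$.

Choose $\beta\in U$ with $W=N(\beta)\cap U$ as small as possible. There are at least $|W|^2$ adjacent pairs in $W\times U$, and at most $\mu|U|=o(\rho^2)$ of them lie in $W\times(U\setminus W)$. So $W$ is a near-clique. It contains $N(\beta)\setminus N(\beta^g)$, as required.\qed

\section{Stars}\label{s:stars}

Clique geometries in primitive schemes were constructed in~\cite{SW} under hypotheses that include $\rho=o(n^{2/3})$. In our setting, two points may lie in several large cliques.

\begin{theorem}\label{t:stars}
There are numbers $\omega\asymp\rho$ and $\ell=O(1)$ with the following properties. Call a maximal clique with more than $\omega/2$ points a star. Let $P$ be the set of all stars, $[\alpha]$ the set of stars containing $\alpha$, and $\iota(\alpha,\beta)=|[\alpha]\cap[\beta]|$. Then
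\begin{enumerate}
\item[(1)] each star has $(1+o(1))\omega$ points, $|[\alpha]|=\ell$ for all $\alpha$, and $|P|\asymp q$;
\item[(2)] $\iota(\alpha,\beta)$ depends only on $r(\alpha,\beta)$; it equals $\ell$ only for $\alpha=\beta$, and equals $0$ exactly for $\alpha\not\sim\beta$;
\item[(3)] for all $\alpha$ and $a\in[\alpha]$, there are $\gtrsim q$ points $\beta$ with $[\beta]\supseteq[\alpha]-a$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $s\in S$ contain the pair given by Theorem~\ref{t:near}. For $(\alpha,\beta)\in s$, put $X=N(\beta)\setminus N(\alpha)$ and $\omega=|X|$; by Lemma~\ref{l:gap}, $\omega\asymp\rho$. The number of adjacent pairs in $X^2$ differs by at most $\mu\omega$ from $\sum_{\gamma\in X}|N(\gamma)\cap N(\beta)|$, and this sum is the same for all $(\alpha,\beta)\in s$. So $X$ is always a near-clique.

The points of $X$ that are adjacent to at least two thirds of $X$ form a clique of size $(1-o(1))\omega$. Extend it, together with $\beta$, to a maximal clique $a$. Then $\alpha\notin a$ and $|a|\le\omega+\mu$. Any other maximal clique containing $\beta$ but not $\alpha$ has at most $2\mu+|X\setminus a|=o(\omega)$ points. Every maximal clique is entered by a pair of $s$. Hence each star has $(1+o(1))\omega$ points, and each pair of $s$ enters exactly one star.

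A pair of $s$ leaves at most one star, because $|N(\alpha)\setminus N(\beta)|=\omega$. As $s$ is strongly connected, $|[\alpha]|$ is a constant $\ell$, and each pair of $s$ leaves exactly one star. The stars through a point lie in a set of size $\rho$ and pairwise share $o(\rho)$ points. So $\ell=O(1)$ and $|P|\asymp n/\omega\asymp q$.\smallskip

(2) Put $v=s\cup s^*$ and $R(\gamma)=\{\beta\in N(\gamma):\ \iota(\beta,\gamma)=0\}$. Let $\Theta$ be the number of triples $(\alpha,\beta,\gamma)$ with $(\alpha,\beta)\in v$, $\alpha\not\sim\gamma$ and $\beta\in R(\gamma)$. For $(\alpha,\beta)\in v$, all but $o(\omega)$ points of $N(\beta)\setminus N(\alpha)$ lie in a star through $\beta$. So $\Theta=o(nn_v\omega)$.

By Lemma~\ref{l:gen}, only $o(n_v)$ pairs of $v$ lead from a given point of $R(\gamma)$ to $N(\gamma)\setminus R(\gamma)$. Lemma~\ref{l:gap} now gives
\begin{equation}\label{e:R}
\Theta\gtrsim n_v\sum_\gamma|R(\gamma)|.
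\end{equation}
Since $|R(\gamma)|=\rho-(\ell+o(1))\omega$ for all $\gamma$, it follows that $|R(\gamma)|=o(\omega)$ for all $\gamma$. Hence $|N(\alpha)\cap N(\beta)|=(\iota(\alpha,\beta)+o(1))\omega$, and $\iota(\alpha,\beta)$ is determined by $r(\alpha,\beta)$. The equivalence relation $\iota=\ell$ is thus in $S^\cup$; it is the diagonal by primitivity.

In particular, $n_v\le\ell|P|\lesssim n/\omega$, and $\Theta=o(n^2)$. By coherence, $\Theta$ is a multiple of $|t|=nk$. So $\Theta=0$, and all sets $R(\gamma)$ are empty by~\eqref{e:R}.\smallskip

(3) Consider the lazy random walk $\beta_0,\beta_1,\ldots$ on $v$ with uniform initial point. By Lemma~\ref{l:gap}, the mean of $|N(\beta_0)\cap N(\beta_i)|$ is at most $(1-\lambda/2)^i\rho+\rho/q$. So there is $i=O(1)$ for which $\iota(\beta_0,\beta_i)=0$ with probability at least $1/2$. Each step enters at most one star, and by Lemma~\ref{l:gen} it enters a prescribed star with probability at most $2/q$. Given $\beta_0$, the walk therefore ends at a prescribed point $\gamma\not\sim\beta_0$ with probability $O(q^{-\ell})$. Hence $n\gtrsim q^\ell$.

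For a small constant $\kappa>0$, consider the pairs $(\alpha,a)$, $a\in[\alpha]$, that admit at most $\kappa q$ points $\beta$ as in (3). Their number is at most $\kappa q|P|^{\ell-1}<n$. So some point $\alpha_0$ occurs in none of them. Whenever $\iota(\alpha_0,\gamma)=1$, there are thus $\gtrsim q$ points $\beta$ with $\iota(\alpha_0,\beta)=\ell-1$ and $\iota(\beta,\gamma)=0$. By coherence, the same holds for any point $\alpha$ in place of $\alpha_0$. It remains to take $\gamma$ with $[\alpha]\cap[\gamma]=\{a\}$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

We keep the notation of Theorem~\ref{t:stars}. The group $\aut(\cX)$ acts faithfully on~$P$.

\subsection{Stable relations.}
We say that a pair $(\alpha,\beta)$ {\it exchanges} $a$ for $b$ if $[\beta]=[\alpha]-a+b\ne[\alpha]$. Let $u$ be a basis relation consisting of such pairs. For $a\in[\alpha]$ and $b\notin[\alpha]$, put
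$$
w(\alpha,a)=|\alpha u\setminus a|,\qquad f(\alpha,b)=|\alpha u\cap b|\le\ell.
$$
If $(\alpha,\beta)\in u$ exchanges $a$ for $b$, then exactly $w(\alpha,a)+f(\alpha,b)-1$ points $\beta'\in\alpha u$ satisfy $\iota(\beta,\beta')\ge\ell-1$. By coherence,
\begin{equation}\label{e:wf}
w(\alpha,a)+f(\alpha,b)=\Lambda,
\end{equation}
where $\Lambda$ depends only on $u$. Since $\sum_aw(\alpha,a)=n_u$, we have $\Lambda>n_u/\ell\gtrsim q$.

The relation $u$ is called {\it stable} if for all $(\alpha,\beta)\in u$ and $s\in S$, at most $n_s/(4\ell)$ points $\gamma\in\alpha s$ satisfy
\begin{equation}\label{e:st}
\iota(\alpha,\gamma)=\iota(\beta,\gamma)\quad\text{and}\quad r(\alpha,\gamma)\ne r(\beta,\gamma).
\end{equation}
By coherence, it is enough to check this for one pair $(\alpha,\beta)\in u$. Counting the triples in two ways gives an equivalent condition: for all $\alpha$ and $\gamma$, at most $n_u/(4\ell)$ points $\beta\in\alpha u$ satisfy~\eqref{e:st}.

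\begin{lemma}\label{l:twin}
There are distinct stars $a$ and $b$ such that, for all but $o(\omega)$ points $\alpha\in a$, some pair $(\alpha,\beta)$ exchanges $a$ for $b$ and lies in a stable relation.
\end{lemma}
\begin{proof}
Given distinct stars $a$ and $b$, call a set $X\subseteq P$ {\it free} if some automorphism fixes every star of $X$ and takes $a$ to $b$. We can choose $a$ and $b$ so that $[\alpha']\cup[\gamma']$ is free for all but $n^2/\ln n$ pairs $(\alpha',\gamma')$. Indeed, otherwise the stars of $O(\ln^2n)$ random pairs would have trivial pointwise stabilizer with positive probability, and then $\ln|\aut(\cX)|\lesssim\ln^3n$.

Let $\iota(\alpha,\gamma)=i$. By Theorem~\ref{t:stars}(3), we can replace the $i$ common stars in $[\gamma]$ one after another. This gives $\gtrsim q^i$ points $\gamma'\not\sim\alpha$ with $[\gamma']\cap[\gamma]=[\gamma]\setminus[\alpha]$. Put $s=r(\alpha,\gamma)$. By coherence, every point $\gamma'\not\sim\alpha$ shares $\ell-i$ stars with some point of $\alpha s$. A point of $\alpha s$ serves for $O(q^i)$ points $\gamma'$, and so
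\begin{equation}\label{e:ns}
n_s\gtrsim n/q^i.
\end{equation}

Call $(\alpha,\gamma)$ {\it bad} if $\alpha\in a$, $\gamma\notin a$, and $([\alpha]\cup[\gamma])-a$ is not free. For a bad pair with $\iota(\alpha,\gamma)=i$, take $\gamma'$ as above and $\alpha'$ with $[\alpha']\supseteq[\alpha]-a$. We obtain $\gtrsim q^{i+1}$ pairs $(\alpha',\gamma')$ for which $[\alpha']\cup[\gamma']$ is not free, and each of them arises from $O(1)$ bad pairs. So there are $o(n^2/q^{i+1})=o(\omega n/q^i)$ bad pairs with $\iota=i$. By~\eqref{e:ns}, all but $o(\omega)$ points $\alpha\in a$ have the following property: for every $s\in S$, the pair $(\alpha,\gamma)$ is bad for only $o(n_s)$ points $\gamma\in\alpha s$.

Let $\alpha$ be such a point. Taking $s=t$, we see that $[\alpha]-a$ is free. So some pair $(\alpha,\beta)$ exchanges $a$ for $b$. If $\gamma\notin a$ and $(\alpha,\gamma)$ is not bad, then an automorphism takes $(\alpha,\gamma)$ to $(\beta,\gamma)$. Hence, if $\gamma\in\alpha s$ satisfies~\eqref{e:st}, then either $(\alpha,\gamma)$ is bad or $\gamma\in a\cap b$. By Lemma~\ref{l:gen}, $|\alpha s\cap b|=o(n_s)$. Thus $r(\alpha,\beta)$ is stable.
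\end{proof}

\begin{lemma}\label{l:exact}
Let $u$ be stable, and let $(\alpha,\beta)\in u$ exchange $a$ for $b$. Then $r(\alpha,\gamma)=r(\beta,\gamma)$ for all $\gamma\notin a\cup b$.
\end{lemma}
\begin{proof}
By~\eqref{e:wf}, the set $\alpha u\setminus a$ contains more than $n_u/\ell-\ell$ points $\beta'$. For each of them, $[\beta']=[\alpha]-a+b'$. Discard $\beta$ and the at most $\ell$ points with $b'\in[\gamma]$. The remaining points satisfy $\iota(\alpha,\beta')=\iota(\beta,\beta')$, so by stability at most $n_u/(4\ell)$ of them lie outside $\beta u$. Discard these too.

We are left with more than $n_u/(2\ell)$ points $\beta'\in\alpha u\cap\beta u$ such that $\iota(\alpha,\gamma)=\iota(\beta',\gamma)=\iota(\beta,\gamma)$. By the second form of stability, applied at $\alpha$ and at $\beta$, one of them satisfies $r(\alpha,\gamma)=r(\beta',\gamma)=r(\beta,\gamma)$.
\end{proof}

\begin{lemma}\label{l:lines}
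There is exactly one stable relation $u$, and it is symmetric. For all $\alpha$ and $a\in[\alpha]$, the set $\alpha u\setminus a$ is nonempty, and any two distinct points of it form a pair of $u$.
\end{lemma}
\begin{proof}
A stable relation exists by Lemma~\ref{l:twin}. Let $u$ and $u'$ be stable, and let $\beta\in\alpha u\setminus a$ and $\beta'\in\alpha u'\setminus a$ be distinct. Lemma~\ref{l:exact} shows that
\begin{equation}\label{e:uu}
r(\beta,\beta')=u'\quad\text{and}\quad r(\beta',\beta)=u.
\end{equation}
For $u'=u$, such points exist by~\eqref{e:wf}. This gives $u=u^*$ and the last assertion.

Fix a star $c$, and call $\alpha\in c$ active if there is a point $\alpha'\in\alpha u\setminus c$. Let $\alpha$ be active, and let $(\alpha,\beta)\in u$ exchange $a\ne c$ for $b$. Since $|c|>3\mu$, there is $\gamma\in c$ outside $N(\alpha')\cup a\cup b$. By Lemma~\ref{l:exact}, $r(\alpha,\gamma)=r(\beta,\gamma)$. So $\beta u$, like $\alpha u$, contains a point not adjacent to $\gamma$. That point lies outside $c$, and $\beta$ is active.

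As $u$ is connected, every point of $c$ is joined to an active point by a path of $u$ inside $c$. Thus all points of $c$ are active. Now \eqref{e:uu} also gives uniqueness.
\end{proof}

\subsection{The points.}
From now on, $u$ is the stable relation. Join two stars if a pair of $u$ exchanges one for the other. Let $P_1,\ldots,P_d$ be the components of the resulting graph $\Gamma$ on $P$. Since $u$ is connected, the number $h_i=|[\alpha]\cap P_i|\ge1$ does not depend on $\alpha$.

\begin{lemma}\label{l:const}
The functions $w$ and $f$ are constant.
\end{lemma}
\begin{proof}
Let $(\alpha,\beta)\in u$ exchange $a$ for $b$, and let $\gamma\notin a\cup b$. The sum
$$
\sum_{c\in[\alpha]}|\gamma u\cap c|=\sum_{\gamma'\in\gamma u}\iota(\alpha,\gamma')
$$
depends only on $r(\alpha,\gamma)=r(\beta,\gamma)$. Hence $f(\gamma,a)=f(\gamma,b)$.

By~\eqref{e:wf} and Lemma~\ref{l:lines}, all degrees in $\Gamma$ are at least $\Lambda-\ell\gtrsim|P|$. So the components have bounded diameter, and a random choice gives a dominating set of size $O(\ln q)$. Adding shortest paths, we get a dominating set of size $O(\ln q)$ whose intersection with each $P_i$ is connected. Some point $\gamma$ lies in none of its stars, because $\omega\ln q=o(n)$. Each set $P_i\setminus[\gamma]$ is then connected in $\Gamma$, and so $f(\gamma,\cdot)$ has a constant value $f_i$ on it.

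By Lemma~\ref{l:lines} and~\eqref{e:wf}, $f_i\ge1$ and $w(\gamma,a)=\Lambda-f_i$ for $a\in[\gamma]\cap P_i$. Counting the exchanges at $\gamma$ inside $P_i$, we get $h_i(\Lambda-f_i)=(|P_i|-h_i)f_i$, that is,
\begin{equation}\label{e:fi}
f_i=\Lambda h_i/|P_i|.
\end{equation}
Now $nh_i/|P_i|$ is the mean size of a star in $P_i$. So $f_i=(1+o(1))\Lambda\omega/n$, and the bounded integers $f_i$ coincide. Thus $w(\gamma,\cdot)$ and $f(\gamma,\cdot)$ are constants, say $w$ and $f$.

For any point $\alpha$, we have $\sum_aw(\alpha,a)=\sum_bf(\alpha,b)=n_u$. Summing \eqref{e:wf} over $\alpha u$ gives $\sum_aw(\alpha,a)^2+\sum_bf(\alpha,b)^2=\Lambda n_u$. Therefore
$$
\sum_{a\in[\alpha]}(w(\alpha,a)-w)^2+\sum_{b\notin[\alpha]}(f(\alpha,b)-f)^2
$$
does not depend on $\alpha$. It vanishes for $\alpha=\gamma$.
\end{proof}

\begin{lemma}\label{l:points}
The components $P_i$ have the same size $m\asymp q$, and $h_i=f$ for all~$i$. The sets $[\alpha]$ are all the subsets of $P$ having $f$ elements in each $P_i$, and $u$ consists of all pairs with $\iota=\ell-1$.
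\end{lemma}
\begin{proof}
For each star $a$, we have $|a|w=(n-|a|)f$, so all stars have the same size. For distinct stars $a$ and $b$, let $E(a,b)$ be the number of pairs of $u$ that exchange $a$ for $b$. There are $f|a\setminus b|$ pairs of $u$ leading from $a\setminus b$ to $b$, and $w|a\cap b|$ of them end in $a$. Hence
$$
E(a,b)=f|a\setminus b|-w|a\cap b|.
$$
If $(\alpha,\beta)\in u$ exchanges $a$ for $b$, then $a\setminus b=\{\gamma:\ \iota(\alpha,\gamma)>\iota(\beta,\gamma)\}$. By coherence, $E(a,b)$ therefore has the same value $E$ on all edges of $\Gamma$. By Lemmas~\ref{l:twin} and~\ref{l:lines}, $E=(1-o(1))|a|$.

Let $b$ and $b'$ be distinct neighbors of $a$ in $\Gamma$. As $E>|a|/2$, both exchanges occur at some point of $a$. By Lemma~\ref{l:lines}, $b$ and $b'$ are joined. So each component is a complete graph, and $(|P_i|-1)E=|a|w$. Thus all $P_i$ have the same size $m=(1+o(1))\Lambda$. By~\eqref{e:fi}, $h_i=(1+o(1))f$, whence $h_i=f$.

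The last equality says that at every point $\alpha$, each star of $[\alpha]\cap P_i$ is exchanged for each star of $P_i\setminus[\alpha]$ by a pair of $u$. The remaining assertions follow.
\end{proof}

\subsection{The basis relations.}
Lemma~\ref{l:points} identifies $\Omega$ with the set of $d$-tuples of $h$-subsets of an $m$-set, where $h=f=O(1)$ and $m\to\infty$. It remains to verify the two conditions of Definition~\ref{d:sand}.

By Lemma~\ref{l:exact}, $r(\alpha,\gamma)$ does not change if a star belonging to just one of $[\alpha]$ and $[\gamma]$ is replaced by a star of the same component that belongs to neither. Such replacements connect all pairs with a given intersection. So $r(\alpha,\gamma)=\Phi([\alpha]\cap[\gamma])$ for some function $\Phi$.

Let $X+a$ and $X+b$ be two possible intersections, where $a$ and $b$ are distinct stars of one component and lie outside $X$. Choose a pair $(\alpha,\beta)$ exchanging $a$ for $b$, and a point $\gamma$, so that $[\alpha]\cap[\gamma]=[\beta]\cap[\gamma]=X$. Consider the multiset of the relations $r(\alpha,\gamma')$, where $\gamma'\in\gamma u$ and $\iota(\alpha,\gamma')=|X|+1$. It consists of the relations $\Phi(X+c)$, $c\in[\alpha]\setminus X$, taken $h-|X\cap P_i|$ times for $c\in P_i$. Since $r(\alpha,\gamma)=r(\beta,\gamma)$, this multiset is the same for $\beta$. Hence $\Phi(X+a)=\Phi(X+b)$. It follows that $r(\alpha,\gamma)$ depends only on the type of $(\alpha,\gamma)$, which is the first condition.

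For the second condition, let $Y(\alpha,\gamma)$ be the Young diagram with row lengths $y_i=h-|[\alpha]\cap[\gamma]\cap P_i|$. We show by induction on its size that it is determined by $r(\alpha,\gamma)$. This relation determines $\sum y_i=\ell-\iota(\alpha,\gamma)$. It also determines $\sum y_i^2$, which is the number of points $\gamma'\in\gamma u$ with $\iota(\alpha,\gamma')>\iota(\alpha,\gamma)$. By coherence and induction, it determines the set of the diagrams $Y(\alpha,\gamma')$ for these points, i.e., of all diagrams obtained from $Y(\alpha,\gamma)$ by removing a box. If there are at least two such diagrams, then $Y(\alpha,\gamma)$ is their union. If there is only one, then $Y(\alpha,\gamma)$ is a rectangle with row length $\sum y_i^2/\sum y_i$.

Thus $\cX$ is a Cameron sandwich, and Theorem~\ref{t:main} is proved.\qed

\end{document}
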